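\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\dv}{div}

\title[Reaction-diffusion systems and mean curvature]{The asymptotics of reaction-diffusion systems without a comparison principle and generalized motion by mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the sharp interface limit of bistable reaction-diffusion systems which need have neither a comparison principle nor a gradient structure. We prove that, for every balanced system close to the onset of bistability, the limiting interface follows the level-set mean curvature flow. The convergence holds in every dimension, for all times and through arbitrary singularities. The data need not be prepared, and the distance to the onset stays fixed in the limit. The proof combines (i)~a nonlinear Carleman estimate, built from the standing wave, its adjoint and the signed distance to a moving hypersurface, with (ii)~the description of generalized fronts by smooth barriers.
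\end{abstract}

\maketitle

\noindent{\bf AMS Class. Numbers:} 35K57, 35B25, 53E10, 35D40.

\section{Introduction}

We derive motion by mean curvature, globally in time and past singularities, from bistable reaction-diffusion systems. For a single equation this is classical and rests on the maximum principle. For coupled systems the problem has remained open unless there is some special structure. Here we solve it for all balanced systems near a nondegenerate cusp or pitchfork point, that is, near the onset of bistability. The number of components is arbitrary and cross-diffusion is allowed.

\smallskip
We are concerned with the limit $\ep\to0$ in
\begin{equation}\label{rd}
u^\ep_t=D\Delta u^\ep+\frac1{\ep^2}F(u^\ep,\alpha)\ \text{ in }\ \R^d\times(0,\infty),\qquad u^\ep(\cdot,0)=u_0,
\end{equation}
where $d\ge2$, $u^\ep$ takes values in $\R^m$, $D$ is a constant matrix, and $F$ is smooth in $u$ and in a finite dimensional parameter $\alpha$. With $L_0=F_u(0,0)$, we assume that
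\begin{equation}\label{h1}
\begin{cases}
F(0,0)=0,\ \text{ $0$ is an algebraically simple eigenvalue of $L_0$, and}\\
\text{the other eigenvalues of $L_0$ have negative real parts.}
\end{cases}
\end{equation}
Let the column $r_0$ and the row $\ell_0$ satisfy $L_0r_0=0$, $\ell_0L_0=0$ and $\ell_0r_0=1$. We require that the system be parabolic and free of diffusive instabilities, that is,
\begin{equation}\label{h2}
\begin{cases}
\text{the eigenvalues of $D$ have positive real parts, }\ \ell_0Dr_0>0,\ \text{ and,}\\
\text{for each $k>0$, the eigenvalues of $L_0-kD$ have negative real parts,}
\end{cases}
\end{equation}
and that the origin be a stable cusp point, that is, for some $r_1\in\ker\ell_0$,
\begin{equation}\label{h3}
F(sr_0+s^2r_1,0)=O(s^3)\quad\text{and}\quad\lim_{s\to0}s^{-3}\ell_0F(sr_0+s^2r_1,0)<0 .
\end{equation}

Let $B\subset\R^m$ be a small open ball centered at the origin. We call $\alpha$ \emph{bistable} if $F(\cdot,\alpha)$ has two distinct zeros $a_\pm\in B$ at which the eigenvalues of $F_u$ have negative real parts. We call it \emph{balanced} if, in addition, there is a standing wave $Q:\R\to B$, that is, a solution of
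\begin{equation}\label{wave}
DQ''+F(Q,\alpha)=0\ \text{ in }\ \R,\qquad Q(-\infty)=a_+,\quad Q(+\infty)=a_- .
\end{equation}
This replaces the condition that the wells have equal depth. The coefficient of the curvature will be
\begin{equation}\label{sigma}
\sigma=\frac{\int_\R\phi DQ'\,dx}{\int_\R\phi\,Q'\,dx},\quad\text{where the row $\phi\not\equiv0$ is bounded and }\ \phi''D+\phi F_u(Q,\alpha)=0 .
\end{equation}

Balanced parameters are easy to find (Lemma~\ref{exist}). They occur on every path across the bistable region, and all small bistable parameters are balanced if $F$ is odd. An example is the parametrically forced complex Ginzburg-Landau equation
\[
A_t=(1+ib_1)\Delta A+\ep^{-2}\Big[(-1+ib_0)A+\big(\sqrt{1+b_0^2}+\alpha\big)\bar A-(1+ib_2)|A|^2A\Big].
\]
Here the eigenvalues of $L_0-k(1+ib)$ are $-1-k\pm(1+b_0^2-(b_0-kb)^2)^{1/2}$, so that $\ell_0(1+ib)r_0=1-b_0b$. Our assumptions therefore hold if $b_0b_1<1$ and $b_0b_2<1$, and every small $\alpha>0$ is balanced. Another example is the vectorial Allen-Cahn equation with two wells of equal depth, close to the critical point where they merge.

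\smallskip
The generalized motion with normal velocity $-\sigma$ times the mean curvature is given (\cite{CGG,ES}) by the level sets of the bounded, uniformly continuous viscosity solution $w$ of
\begin{equation}\label{ls}
w_t=\sigma|\nabla w|\dv\Big(\frac{\nabla w}{|\nabla w|}\Big)\ \text{ in }\ \R^d\times(0,\infty),\qquad w(\cdot,0)=w_0\in\mathrm{BUC}(\R^d).
\end{equation}
Given a continuous $u_0$, let $\mathcal O_\pm$ be the open set of $x$ such that $u_0(x)$ lies in the basin of attraction of $a_\pm$ for $\dot u=F(u,\alpha)$. We take any $w_0$ with
\begin{equation}\label{data}
\{w_0>0\}\subset\mathcal O_+\quad\text{and}\quad\{w_0<0\}\subset\mathcal O_- .
\end{equation}
Equality in both inclusions is achieved by truncated distance functions.

\smallskip
Our result is the following.

\begin{theorem}\label{main}
Assume \eqref{h1}, \eqref{h2} and \eqref{h3}. For every sufficiently small $B$ there is $\alpha_0>0$ such that, for each balanced $\alpha$ with $|\alpha|<\alpha_0$, the number $\sigma$ in \eqref{sigma} is well defined and positive, and the following holds. For every continuous $u_0:\R^d\to B$, the solution $u^\ep$ of \eqref{rd} is global and bounded. If $w$ solves \eqref{ls} with $w_0$ as in \eqref{data}, then, as $\ep\to0$,
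\[
u^\ep\to a_\pm\quad\text{locally uniformly in }\ \{(x,t)\in\R^d\times(0,\infty):\ \pm w(x,t)>0\}.
\]
\end{theorem}

The conclusion is the same as for the scalar Allen-Cahn equation. In particular, it identifies the limit of the whole family whenever the front does not fatten. To our knowledge, this is the first derivation of mean curvature flow past singularities from systems which are coupled at leading order and are neither order preserving nor variational.

\smallskip
For scalar equations, convergence to the level-set flow is due to Evans, Soner and Souganidis \cite{ESS}. It was developed into a general theory of monotone evolutions by Barles, Soner and Souganidis \cite{BSS} and Barles and Souganidis \cite{BS}. Ilmanen \cite{I} obtained Brakke flows, using the maximum principle to control the discrepancy of the energy.

\smallskip
For systems, the formal analysis goes back to Rubinstein, Sternberg and Keller \cite{RSK}. Comparison arguments still apply to competition systems (see Mori \cite{Mori}), and to systems in which the other unknowns enter the bistable equation at lower order in $\ep$ (see Alfaro, Hilhorst and Matano \cite{AHM}). For gradient systems, Moser \cite{Moser} and Fischer and Marveggio \cite{FM} proved convergence while the limit is smooth, and Laux and Simon \cite{LS} proved it for all times assuming that the energies converge.

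The first unconditional global result for a coupled Allen-Cahn system was obtained recently by Laux and Takasao \cite{LT}. It allows any number of phases, but concerns a specially designed potential whose coupling term is of lower order in $\ep$. For fixed potentials and $d=2$, Dai, Fu, Wang and Wang \cite{DFWW} found an evolution law for the limiting energy, which reduces to motion by curvature if there is equipartition. Thus Theorem~\ref{main} appears to be new for gradient systems as well.

\smallskip
We treat only two phases, and we make no claim far from the onset. Some restriction of this kind is to be expected, since Gomila, Colet, Oppo and San Miguel \cite{G} found, formally and numerically, stable droplets in other regimes of the forced Ginzburg-Landau equation. On the other hand, the theorem does not follow from the scalar one through an amplitude equation. For fixed $\alpha$, such an approximation has an error independent of $\ep$ and is valid only for times $O(\ep^2)$.

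\smallskip
Our substitute for the comparison principle comes from the identity
\begin{equation}\label{model}
\frac d{dt}\int e^{x\cdot n}y^3\,dx=-6\int e^{x\cdot n}\,y\,|\nabla y+y(1-y)n|^2\,dx\qquad(|n|=1)
\end{equation}
for rapidly decaying solutions of $y_t=\Delta y-y(1-y)(1-2y)$. Its right side vanishes to second order on planar waves. We show that this property can be kept exactly for the system, if $y^3$ and the rate of the exponential are adapted to the adjoint of the true standing wave. Replacing $x\cdot n$ by the distance to a moving hypersurface then gives a Carleman estimate (Proposition~\ref{carl}), which prevents the interface from crossing smooth barriers.

Several ingredients are borrowed. The vector $\nabla y+y(1-y)n$ is a version of the shape defect function of An, Henderson and Ryzhik \cite{AHR}, and is related to the relative entropy of Fischer, Laux and Simon \cite{FLS}. Exponentially weighted energies for gradient systems appear, for example, in Lucia, Muratov and Novaga \cite{LMN}. The spatial center manifold reduction is due to Kirchg\"assner \cite{K}, and global bounds by repeated use of an amplitude equation are due to Schneider \cite{S}.

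\smallskip
Section 2 reduces the problem to a statement about smooth barriers. Sections 3 and 4 describe the standing wave and give the a priori bounds. The Carleman estimate and the proof of Theorem~\ref{main} are in Section 5.

\smallskip
Throughout, $y_+=\max(y,0)$ and $B_l(x)$ is a ball in $\R^d$. We write $o(1)$ for quantities which become arbitrarily small when first $B$ and then $\alpha_0$ are taken small. Positive constants $c,C$ are independent of $\alpha$ and $\ep$. Constants $c',C'$ may depend on $\alpha$ and on the barrier, but not on $\ep$.

\section{Barriers and generalized motion by mean curvature}

We use three standard facts about \eqref{ls}.
\begin{itemize}
\item A continuous nondecreasing function of a solution is a solution \cite{CGG,ES}.
\item A bounded upper semicontinuous subsolution which lies below a bounded uniformly continuous solution at $t=0$ stays below it \cite{GGIS}.
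\item To verify the subsolution property at a point where the test function $\varphi$ has $\nabla\varphi=0$, it suffices to show that $\varphi_t\le0$ when also $\nabla^2\varphi=0$ \cite{BG}.
\end{itemize}

A \emph{barrier} is a smoothly varying family $(\Omega_t)_{t\in[t_0,t_1]}$ of smooth bounded open sets whose signed distance function $\rho$, taken positive inside, satisfies
\[
\rho_t<\sigma\Delta\rho\quad\text{on }\ \{\rho=0\}.
\]
The balls $\{|x-x_0|^2<s^2-2\sigma d\,t\}$ form a barrier on any compact interval of times on which they are nonempty. The next lemma is a form of the geometric characterization of generalized flows in \cite{BS}. We include the short proof.

\begin{lemma}\label{geom}
Let $\Sigma\subset\R^d\times[0,\infty)$ be closed. Assume that, for every barrier with $t_0>0$ and $\overline\Omega_{t_0}\times\{t_0\}$ disjoint from $\Sigma$, the sets $\Omega_t\times\{t\}$, $t_0<t<t_1$, are disjoint from $\Sigma$. If $w$ solves \eqref{ls} and $w\ge0$ on $\Sigma\cap\{t=0\}$, then $w\ge0$ on $\Sigma$.
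\end{lemma}

\begin{proof}
It is enough to show that ${\bf 1}_\Sigma$ is a subsolution, since then ${\bf 1}_\Sigma\le(1+jw)_+$ for all $j>0$. There is nothing to check outside $\Sigma$. Let $(\bar x,\bar t)\in\Sigma$ with $\bar t>0$, and let $\varphi$ be smooth, with $\varphi(\bar x,\bar t)=0$ and $\varphi\ge0$ on $\Sigma$ near $(\bar x,\bar t)$.

Suppose that $\nabla\varphi=0$, $\nabla^2\varphi=0$ and $\varphi_t>0$ at $(\bar x,\bar t)$. For small $s>0$ we have $\varphi(x,\bar t-s)<0$ when $|x-\bar x|^2\le4\sigma ds$. The barrier $\{|x-\bar x|^2<2\sigma d(\bar t+s-t)\}$, started at $\bar t-s$, then shows that $(\bar x,\bar t)\notin\Sigma$, a contradiction.

Suppose next that $\nabla\varphi\ne0$ and $\varphi_t>\sigma|\nabla\varphi|\dv(\nabla\varphi/|\nabla\varphi|)$ at $(\bar x,\bar t)$. In a small ball around $\bar x$ consider
\[
\tilde\varphi=\varphi+\big(A_1+A_2(t-\bar t)\big)|x-\bar x|^4+(t-\bar t)^2 .
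\]
By Sard's theorem, applied to $\varphi(\cdot,\bar t)/|\cdot-\bar x|^4$, we can choose $A_1>0$ so that $\tilde\varphi(\cdot,\bar t)$ is positive on the boundary of the ball and has $0$ as a regular value. For large $A_2$, the function $\tilde\varphi$ satisfies the same strict inequality on all of its zero set at time $\bar t$. Hence, for small $s$, the sets $\{\tilde\varphi(\cdot,t)<s^2/2\}$, $|t-\bar t|\le s$, form a barrier. It contains $(\bar x,\bar t)$, while $\varphi<0$ on its closure at time $\bar t-s$. This is again a contradiction.
\end{proof}

\section{The standing wave and its adjoint}

Rescaling $x$ and $r_0$, we assume that $\ell_0Dr_0=1$ and that the limit in \eqref{h3} is $-2$. For small $B$ the origin is the only zero of $F(\cdot,0)$ in $\overline B$, so $a_\pm\to0$ as $\alpha\to0$. From now on $\alpha$ is bistable and is omitted from the notation.

Let $\nu$ be the eigenvalue of $F_u(a_-)$ near $0$. Let $r$ and $\ell$ be its right and left eigenvectors, with $\ell_0r=\ell r=1$, and set
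\[
L=F_u(a_-)-\nu I,\qquad\Pi=I-r\ell,\qquad\delta=\ell(a_+-a_-).
\]
Then $Lr=0$, $\ell L=0$ and $|e^{tL}\Pi|\le Ce^{-ct}$. The implicit function theorem gives, for small $s$, a unique small $v(s)\in\ker\ell$ and a scalar $\gamma(s)$ with
\begin{equation}\label{LSred}
F(a_-+sr+v(s))=\gamma(s)r,\qquad v(0)=v'(0)=0,\quad\gamma'(0)=\nu,\quad\gamma'''=-12+o(1).
\end{equation}
The zeros of $F$ in $B$ correspond to zeros of $\gamma$. In particular $\delta\ne0$, and we may assume $\delta>0$ after changing the signs of $r_0$ and $\ell_0$. At a zero we have $\det F_u=\gamma'\det(\Pi F_u|_{\ker\ell})$, so $\gamma'(0)$ and $\gamma'(\delta)$ are negative. Therefore, for some $\theta\in(0,1)$,
\begin{equation}\label{cubic}
\gamma(s)=-(2+o(1))\,s(s-\theta\delta)(s-\delta).
\end{equation}

For small $h\ge\delta$, the substitution $u(x,t)=a_-+hU(hx,h^2t)$ turns $u_t=D\Delta u+F(u)$ into
\begin{equation}\label{resc}
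U_t=D\Delta U+F^h(U),\qquad F^h(U)=h^{-3}F(a_-+hU)=h^{-2}LU+N(U).
\end{equation}
Since $\nu=O(\delta^2)$, on bounded sets
\begin{equation}\label{Nb}
|N|+|N_U|+|N_{UU}|\le C/h .
\end{equation}

The next lemma expresses the wave and its adjoint as functions of the coordinate $y=\ell U$, on an interval $\cI=[-1/4,5/4]$ slightly larger than its range.

\begin{lemma}\label{profile}
Assume that $\alpha$ is balanced. Then $\mu:=-\nu/\delta^2=1+o(1)$, and there are a scalar $P$, a column $H$ and a row $\Lambda$ such that
\begin{equation}\label{close}
P=y(1-y)+o(1),\quad H=yr+o(1),\quad\Lambda=\ell+o(1)\quad\text{in }\ C^3(\cI),
\end{equation}
$P(0)=P(1)=0$, $H(0)=0$, $\ell H=y$, and, with $J=PH'$,
\begin{equation}\label{ids}
PDJ'+F^\delta(H)=0,\qquad(P(P\Lambda)')'D+\Lambda F^\delta_U(H)=0,\qquad(P\Lambda)'DH'=\Lambda DJ'.
\end{equation}
Moreover, $\phi$ in \eqref{sigma} exists and is unique up to a factor, and
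\begin{equation}\label{sigma2}
\sigma=\int_0^1\Lambda DJ\,dy\Big/\int_0^1\Lambda J\,dy=1+o(1).
\end{equation}
\end{lemma}

\begin{proof}
\emph{The reduction.} We regard $Du''+F(u)=0$ and $\phi''D+\phi F_u(u)=0$ as one first order system for $(u,u',\phi,\phi')$. It is reversible and commutes with $\phi\mapsto-\phi$. By \eqref{h1} and \eqref{h2}, the only zero of $\det(L_0-kD)$ in $[0,\infty)$ is a simple zero at $k=0$. Thus, for $\alpha=0$, the center space at the origin is $\{u,u'\in\R r_0,\ \phi,\phi'\in\R\ell_0\}$.

The center manifold theorem with parameters and symmetries \cite[Chapter 2]{HI} gives, for small $\alpha$, a locally invariant graph over this space. It is of class $C^{12}$ jointly with $\alpha$, is tangent to the center space when $\alpha=0$, inherits the symmetries, and contains all orbits which stay in a fixed neighborhood of the origin. Its intersection with $\{\phi=\phi'=0\}$ is a locally invariant surface $\cW$. Along $\cW$ its tangent bundle splits as $T\cW\oplus\cB$, where $\cB$ is a bundle of planes in the $(\phi,\phi')$ space which is invariant under the equation for $\phi$.

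In the coordinates $s=\ell(u-a_-)$ and $p=s'$, the surface $\cW$ is given by $u=\cH(s,p)$, $u'=\cH_1(s,p)$, and the flow on it by $s''=G(s,s')$. Here $\cH$ and $G$ are even in $p$, and $\cH_1$ is odd. At $p=0$ the equation reads
\[
F(\cH(s,0))=-G(s,0)\,D\,\partial_p\cH_1(s,0),\qquad\text{with }\ \partial_p\cH_1=r+o(1).
\]
Applying $\Pi$ gives $\cH(s,0)=a_-+sr+v(s)+O(G(s,0))$. Applying $\ell$, and using $\ell F_u=o(1)$, then gives $\gamma(s)=-(1+o(1))G(s,0)$. Hence $G(s,0)$ equals $s(s-\theta\delta)(s-\delta)$ times a divided difference of $G$, which is $2+o(1)$ and has bounded derivatives. Since $G$ is even in $p$, the function $q$ defined by $s(x)=\delta q(\delta x)$ solves
\begin{equation}\label{qeq}
q''=2q(q-\theta)(q-1)+o(1),
\end{equation}
with an error which is small in $C^6$ on bounded sets of $(q,q')$. Along monotone orbits in $\cW$ with $0\le q\le1$ we have, more precisely,
\begin{equation}\label{first}
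\frac{d}{dq}(q')^2=(4+o(1))\,q(q-\theta)(q-1)+O(\delta)(q')^2 .
\end{equation}

\emph{The wave.} Since $Q$ and $Q''$ are small, so is $Q'$, and the wave lies in $\cW$. By reversibility, $q'$ cannot vanish on it, for otherwise $Q$ would be even about a point. Integrating \eqref{first} over $(0,1)$ yields $\theta=1/2+o(1)$, and then $\mu=1+o(1)$ by \eqref{cubic}.

For the limit equation $q''=q(1-q)(1-2q)$, the curve $q'=-q(1-q)$ is the stable manifold of the saddle $(0,0)$ over $[-1/4,3/4]$, and the unstable manifold of the saddle $(1,0)$ over $[1/4,5/4]$. The corresponding pieces for \eqref{qeq} are $C^5$-close to these, and they agree on the overlap because both contain the wave. They form a graph $q'=-P(q)$ over $\cI$. We set $H(y)=\delta^{-1}(\cH(\delta y,-\delta^2P(y))-a_-)$. Since $H(q)'=-J(q)$ and $H(q)''=(PJ')(q)$, the first identity in \eqref{ids} follows.

\emph{The adjoint.} If $X$ solves the linearized equation $DX''+F_u(u)X=0$, the pairing $\phi DX'-\phi'DX$ is constant. It is nondegenerate on $\cB\times T\cW$, because this is so at the origin for $\alpha=0$. Let $(\xi,\xi')=(\ell X,\ell X')$ be the coordinates on $T\cW$. Along the graph over $\cI$ set
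\[
\Upsilon=\exp\Big(-\int_0^s\frac{G_p}{p}\,ds\Big),
\]
which is regular since $G_p$ is odd in $p$. By Liouville's formula, $\Upsilon(s'\xi'-s''\xi)$ is constant along solutions of the linearization of $s''=G(s,s')$. Consequently the section of $\cB$ which represents this linear form through the pairing solves the equation for $\phi$. It has the form $\phi=\Upsilon(s'\ell_1+s''\ell_2)$, where the rows $\ell_j(s,p)$ are bounded with their derivatives and $\ell_1=\ell+o(1)$. Thus
\[
\phi=-\delta^2(P\Lambda)(q)\qquad\text{with }\ \Lambda=\Upsilon(\ell_1-\delta P'\ell_2),
\]
and \eqref{close} holds. The second identity in \eqref{ids} is the equation for $\phi$. The third says that the pairing vanishes for $X=u'$. Both hold where $P\neq0$ and, hence, on $\cI$.

Finally, let $\phi$ be any bounded solution along $Q$. Its small multiples give orbits in the center manifold, so $(\phi,\phi')\in\cB$. Its pairing with $X=Q'$ is constant and tends to $0$ at infinity, and this determines $\phi$ up to a factor. The change of variable $y=q$ gives \eqref{sigma2}.
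\end{proof}

The same reduction produces balanced parameters.

\begin{lemma}\label{exist}
A small bistable $\alpha$ is balanced if $F$ is odd in $u$ for all values of the parameter. It is also balanced if $D$ is symmetric, $F=-\nabla\Phi$ and $\Phi(a_+)=\Phi(a_-)$. In general, every continuous path of small bistable parameters along which $\theta$ passes from $1/3$ to $2/3$ contains a balanced one.
\end{lemma}

\begin{proof}
By \eqref{first}, the stable manifold of $(0,0)$ and the unstable manifold of $(1,0)$ reach the line $q=\theta$ with $q'=-p_-<0$ and $q'=-p_+<0$, respectively, and
\[
p_-^2-p_+^2=(2\theta-1)/3+o(1).
\]
There is a wave if $p_-=p_+$, so the last claim follows by continuity. If $F$ is odd, then $a_+=-a_-$ and $\theta=1/2$, and the reduced equation can be taken invariant under $q\mapsto1-q$. With reversibility this gives $p_-=p_+$. In the gradient case, $\frac12u'\cdot Du'-\Phi(u)$ is conserved. On $\cW$ it is even in $p$, with second derivative $r\cdot Dr+o(1)>0$, and again $p_-=p_+$.
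\end{proof}

\section{The a priori bounds}

Let $K$ be the fundamental solution of $\partial_t-D\Delta-h^{-2}L$, and let $\beta(t)=(1+t/h^2)^{-1}$.

\begin{lemma}\label{kernel}
For $i,j\in\{0,1\}$, $k\le2$ and $\xi\in\mathbb C^d$,
\begin{gather}
|\Pi^i\hat K(\xi,t)\Pi^j|\le C\beta(t)^{i+j}e^{-ct|\mathrm{Re}\,\xi|^2+Ct|\mathrm{Im}\,\xi|^2},\label{symb}\\
|\Pi^i\nabla^kK(x,t)\Pi^j|\le C\beta(t)^{i+j}t^{-(d+k)/2}e^{-c|x|^2/t}.\label{gauss}
\end{gather}
As $h,\alpha\to0$, $K$ converges pointwise to the heat kernel times $r_0\ell_0$.
\end{lemma}

\begin{proof}
For the bounds we may take $h=1$, by scaling. We have $|e^{t(L-kD)}|\le Ce^{-ckt}$ for all $k\ge0$. Indeed, for small $k$ there is a simple eigenvalue $-k\ell Dr+O(k^2)$ and the rest of the spectrum is uniformly stable. For large $k$ the matrix $L/k-D$ is close to $-D$. For the remaining $k$ we use \eqref{h2} and compactness.

Gronwall's inequality now gives \eqref{symb} for $S(t)=e^{t(L-(\xi\cdot\xi)D)}$ when $i=j=0$. The formula
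\[
\Pi S(t)=e^{tL/2}\Pi S(t/2)-(\xi\cdot\xi)\int_{t/2}^te^{(t-s)L}\Pi DS(s)\,ds
\]
gains a factor $e^{-ct}+|\xi|^2$, and hence $(1+t)^{-1}$ after changing $c$ and $C$. The same holds for $S\Pi$, and $\Pi S(t)\Pi=\Pi S(t/2)S(t/2)\Pi$. Shifting the contour in the Fourier integral yields \eqref{gauss}. The spectral decomposition for small $k$ shows that $\hat K(\xi,t)\to e^{-t|\xi|^2}r_0\ell_0$ for real $\xi$, and the last claim follows by dominated convergence.
\end{proof}

Solutions are understood as bounded mild solutions. By \eqref{gauss}, they are unique, are smooth for $t>0$, and continue as long as they stay bounded.

\begin{lemma}\label{apriori}
There is a constant $M$ with the following property. Given $\eta\in(0,1/8)$, let $B$ and then $\alpha_0$ be sufficiently small. Then the solutions of \eqref{resc} with $h=\delta$ and $a_-+\delta U(\cdot,0)\in B$ are global and uniformly bounded, and there is $T_1=T_1(\alpha)$ such that, for $t\ge T_1$ and with $y=\ell U$,
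\begin{equation}\label{class}
|U|+|\nabla U|\le M,\qquad-\eta\le y\le1+\eta,\qquad|\nabla y|^2\le M(y+\eta).
\end{equation}
\end{lemma}

\begin{proof}
Let $R_0=4|r_0|$ and $T=2+4\eta^{-2}$. We claim that there is $h_0>0$ such that, if $\delta\le h\le h_0$, a solution of \eqref{resc} with $|U(\cdot,0)|\le R_0$ is bounded on $[0,2T]$ by a fixed constant, and satisfies \eqref{class} and $|U|\le R_0/2$ on $[T,2T]$.

The lemma follows from the claim. We choose $B$ so that it applies with $h=h_0$. At time $T$ we restart with $\max(h/2,\delta)$ in place of $h$. After finitely many steps $h=\delta$, and from then on we restart at the multiples of $T$.

To prove the claim, we work on the largest interval $[0,t']\subset[0,2T]$ on which $|U|\le M_1$, where $M_1$ is fixed below. In this proof, $C$ may depend on $M_1$ and $T$. Set
\[
H_*(y)=yr+h^{-1}v(hy),\qquad W=U-H_*(y)\in\ker\ell,\qquad g(y)=h^{-3}\gamma(hy).
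\]
By \eqref{LSred} and \eqref{Nb}, $W=\Pi U+O(h)$ and
\begin{equation}\label{slow}
F^h(U)=g(y)r+h^{-2}LW+O(|W|/h).
\end{equation}
In particular $|\ell N(U)|\le C(1+|\Pi U|/h)$. We split $N=r\ell N+\Pi N$ in Duhamel's formula. By \eqref{gauss}, $\pi(t)=\|\Pi U(\cdot,t)\|_\infty$ satisfies
\[
\pi(t)\le C\beta(t)+C\int_0^t\beta(t-s)\Big(1+\frac{\pi(s)}h\Big)ds+\frac Ch\int_0^t\beta(s)^2\,ds .
\]
Since $\int_0^{2T}\beta\le Ch^2|\log h|$, $\beta*\beta\le Ch^2|\log h|\beta$ and $\int_0^\infty\beta^2=h^2$, it follows that $\pi\le C(\beta+h)$. Using Duhamel's formula again, we get
\[
|U|\le C_0R_0+C(t+h|\log h|),\qquad\text{where }\ C_0=\sup\|K(\cdot,t)\|_{L^1}.
\]
If $M_1>C_0R_0+1$, there is therefore $t_*\in(0,1/4)$, independent of $h$, such that $|U|\le C_0R_0+1$ on $[0,4t_*]$.

For $t\ge t_*$ we have $|\Pi U|\le Ch$ and $|\ell N|\le C$. Since $\int_0^\infty s^{-1/2}\beta\,ds\le Ch$, Duhamel's formula gives $|\nabla U|\le C$ for $t\ge2t_*$. Then $|\nabla(N(U))|\le C/h$, and, for $t\ge3t_*$,
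\[
|\nabla^2U|\le C+C\int_0^{2T}\min(s^{-1},s^{-1/2}h^{-1})\,ds+\frac Ch\int_0^\infty s^{-1/2}\beta\,ds\le C|\log h| .
\]
Now \eqref{slow} gives $W_t=h^{-2}LW+O(|\log h|)$, so $|W|\le Ch^2|\log h|$ for $t\ge4t_*$. By interpolation, $|\nabla\Pi U|\le Ch^{1/3}$. For these times,
\[
y_t=(\ell Dr)\Delta y+g(y)+\dv(\ell D\nabla\Pi U)+O(h|\log h|).
\]
Let $\bar y$ solve $\bar y_t=(\ell Dr)\Delta\bar y+g(\bar y)$ with $\bar y=y$ at $t=4t_*$. Duhamel's formula for the heat equation and Gronwall's inequality give $|y-\bar y|\le Ch^{1/3}$.

By \eqref{cubic}, in the relevant range $g\le-(y-1)^3$ for $y\ge1$ and $g\ge-y^3$ for $y\le0$. The scalar maximum principle gives $|\bar y|\le\max(1,|\ell|(C_0R_0+1))$. Since $U=\bar yr+O(h^{1/3})$, we can fix $M_1$, in terms of $C_0$, $r_0$ and $\ell_0$ only, so that $|U|<M_1-1$ for small $h$. Thus $t'=2T$.

The maximum principle also gives $-\eta/2\le\bar y\le1+\eta/2$ for $t\ge T-1$. On $[T,2T]$ we then have $|\nabla\bar y|+|\nabla^2\bar y|\le C_1$, with $C_1$ independent of $\eta$ and $T$, and hence $|\nabla\bar y|^2\le2C_1(\bar y+\eta/2)$. Interpolation shows that $\nabla(y-\bar y)\to0$ uniformly there as $h\to0$. The claim follows.
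\end{proof}

We also need the decay of solutions toward $U=0$. It matters that the rate in (ii) exceeds $1/2$.

\begin{lemma}\label{tails}
Assume that $\alpha$ is balanced. There is $\eta_0=\eta_0(\alpha)>0$ such that every solution of \eqref{resc} with $h=\delta$ and $|U|\le M$ has the following properties for $l\ge C'$.

{\rm(i)} If $|U(\cdot,0)|\le\eta_0$ in $B_l(x)$, then $(|U|+|\nabla U|)(x,t)\le C'e^{-c't}$ for $1\le t\le c'l$.

{\rm(ii)} If $|U|\le\eta_0$ in $B_l(x)\times[t-C'l,t]$, then $(|U|+|\nabla U|)(x,t)\le C'e^{-3l/4}$.
\end{lemma}

\begin{proof}
We have $|F^\delta(U)-(\delta^{-2}L-\mu)U|\le C'|U|^2$. The integral of $e^{3|x|/4}$ against the heat kernel is at most $Ce^{3t/4}$, and $\mu=1+o(1)$. By Lemma~\ref{kernel}, there is therefore $T_0$ such that, for small $\alpha$,
\[
e^{-\mu T_0}\int|K(x,T_0)|e^{3|x|/4}dx\le1/4 .
\]
Let $U^*(x,t)=\sup_{x'}e^{-3|x-x'|/4}|U(x',t)|$. Duhamel's formula and \eqref{gauss} give $U^*(x,t+s)\le C'U^*(x,t)$ for $0\le s\le T_0$, as well as $|\nabla U(x,t+1)|\le C'U^*(x,t)$. They then give
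\[
|U(x,t+T_0)|\le\tfrac14U^*(x,t)+C'U^*(x,t)^2 .
\]
We choose $\eta_0$ so that the right side is at most $U^*/2$ when $U^*\le\eta_0$, and $l_0\ge1$ so that $Me^{-3l_0/4}\le\eta_0$. If $|U(\cdot,t)|\le\eta_0$ in $B_l(x)$, then $U^*(\cdot,t)\le\eta_0$ in $B_{l-l_0}(x)$. Hence $|U(\cdot,t+T_0)|\le\eta_0$ in that ball, and
\[
U^*(x,t+T_0)\le\max\big(\tfrac12U^*(x,t),\,Me^{-3(l-l_0)/4}\big).
\]
Iterating on shrinking balls gives (i), and iterating on a fixed ball gives (ii).
\end{proof}

\section{The asymptotics of the reaction-diffusion system}

In this section $\alpha$ is balanced and $h=\delta$. Let $(\Omega_t)_{t\in[0,t_1]}$ be a barrier. We choose $s_0>0$ so that $\rho$ is smooth and $\sigma\Delta\rho-\rho_t\ge c'$ in $\{|\rho|\le s_0\}$, and we set
\[
\lambda=-P'(1)=1+o(1),\qquad\varrho(x,t)=\ep^{-1}\rho(\ep x,\ep^2t),\qquad n=\nabla\varrho,\qquad\omega=e^{\lambda\varrho}.
\]
In $\{|\varrho|\le s_0/\ep\}$ we have
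\begin{equation}\label{rho}
|n|=1,\quad|\nabla n|+|\varrho_t|\le C'\ep,\quad|\nabla^2n|+|n_t|\le C'\ep^2,\quad\sigma\Delta\varrho-\varrho_t\ge c'\ep .
\end{equation}

The following estimate takes the place of the comparison principle.

\begin{proposition}\label{carl}
There is $\eta\in(0,1/8)$, independent of $\alpha$ and of the barrier, such that the following holds for small $\alpha_0$ and $\ep\le c'$. Let $\tau\le t_1/\ep^2$, and let $U$ be smooth on $\R^d\times[0,\tau]$. Assume that $U$ vanishes near $t=0$ and where $|\varrho|\ge s_0/\ep$, and that it satisfies \eqref{class} with $2M$ and $2\eta$ in place of $M$ and $\eta$. Then
\[
\ep^2\int_0^\tau\!\!\int\omega\,|U|^2\,dx\,dt\le C'\int_0^\tau\!\!\int\omega\,|U_t-D\Delta U-F^\delta(U)|^2\,dx\,dt .
\]
\end{proposition}

\begin{proof}
Let $R=U_t-D\Delta U-F^\delta(U)$. The functions of Lemma~\ref{profile} are evaluated at $y=\ell U\in\cI$. We measure the deviation from a wave with normal $n$ by
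\[
V=U-H,\qquad Z_i=\partial_iU+n_iJ,\qquad z_i=\ell Z_i=\partial_iy+n_iP .
\]
Then $V\in\ker\ell$ and $Z_i=z_iH'+\partial_iV$. Writing $\dv Z=\sum\partial_iZ_i$ and using \eqref{ids}, we find
\begin{align}
U_t&=D\dv Z-(z\cdot n)DJ'+F^\delta(U)-F^\delta(H)-\Delta\varrho\,DJ+R,\label{Ueq}\\
\Delta y&=\dv z-(z\cdot n)P'+PP'-P\Delta\varrho .\label{yeq}
\end{align}

Let $\|f\|_j$ be the norm of $\tilde f=\omega^{1/2}f$ in $L^2(0,\tau;H^j(\R^d))$, where $H^j$ is defined by the multiplier $(1+|\xi|^2)^{j/2}$, and let $\|f\|=\|f\|_0$. For a bounded Lipschitz coefficient $a$ we have $\|a\nabla f\|_{-1}\le C\|a\|_{W^{1,\infty}}\|f\|$. Also $\|\nabla^2f\|_{-2}\le C\|f\|$, and
\begin{equation}\label{conj}
\omega^{1/2}f_t=\tilde f_t+O(\ep)\tilde f,\qquad\omega^{1/2}\Delta f=\Delta\tilde f-\lambda\dv(\tilde fn)+\big(\tfrac14\lambda^2+O(\ep)\big)\tilde f .
\end{equation}
Here and below the constant in $O(\ep)$ is of type $C'$. We set
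\[
\cE=\|Z\|_1,\qquad\cS=\ep\|y\|+\|R\|,
\]
and write $\cN$ for any bound of the form $o(1)\cE+C'\cS$. Note that $C'\ep\cE\le\delta\cE$ for small $\ep$. The constants $C$ do not depend on $\eta$.

\smallskip
\emph{Step 1. The stable components.} By \eqref{Nb} and \eqref{Ueq}, $U_t=\delta^{-2}LV+f$, where
\[
\|f\|\le C(\cE+\|V\|/\delta)+C'\cS .
\]
Hence $y_t=\ell f$ and $V_t=\delta^{-2}LV+f-H'\ell f$. For each $x$ this is an ordinary differential equation in $\ker\ell$, where $e^{tL}$ decays. Young's inequality for convolutions gives
\[
\delta^{-2}\|V\|+\delta^{-1}\sup_t\|\tilde V(\cdot,t)\|_{L^2}\le C\|f\| .
\]
We absorb the term $\|V\|/\delta$ and obtain $\|f\|\le C\cE+C'\cS$. Since $\partial_iV=Z_i-z_iH'$, we also have $\|V\|_2\le C(\|V\|+\cE)$, while $\|V\|_1^2\le\|V\|\,\|V\|_2$. Therefore
\begin{equation}\label{Vest}
\delta^{-1}\|V\|+\|\nabla V\|+\sup_t\|\tilde V(\cdot,t)\|_{L^2}\le\cN,\qquad\|y_t\|\le C\cE+\cN .
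\end{equation}

\smallskip
\emph{Step 2. A Caccioppoli inequality.} If $Y$ vanishes wherever $U$ is required to, and $(\partial_t-D\Delta-\delta^{-2}L)Y=f_1+\Pi f_2$, then
\begin{equation}\label{lin}
\|Y\|_1\le C(\|Y\|+\|f_1\|_{-1}+\delta\|f_2\|).
\end{equation}
To see this, use \eqref{conj} to write an equation for $\tilde Y$ with the operator $\partial_t-D\Delta-\delta^{-2}L+1$. Then apply the Fourier transform in $x$, Young's inequality in $t$, and the following consequences of \eqref{symb}:
\[
\int_0^\infty e^{-t}|\hat K|\,dt\le\frac C{1+|\xi|^2},\qquad\int_0^\infty e^{-t}|\hat K\Pi|\,dt\le\frac{C\delta}{(1+|\xi|^2)^{1/2}} .
\]

Differentiating the first identity in \eqref{ids} gives $F^\delta_U(H)H'=-D(PJ')'$. With this, a direct computation yields
\begin{align*}
(\partial_t-D\Delta-\delta^{-2}L)Z_i={}&N_U(U)Z_i+\partial_iR+O(\ep)(|y|+|z|)-n_i\big(N_U(U)-N_U(H)\big)J\\
&+n_i\big[y_tJ'-(\Delta y-PP')DJ'-(|\nabla y|^2-P^2)DJ''\big].
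\end{align*}
We apply \eqref{lin} with $f_2=N_U(U)Z_i$, for which $\delta\|f_2\|\le C\|Z\|$. The remaining component of this term is
\[
\ell N_U(U)Z_i=-z_i\,\ell D(PJ')'+z_i\,\ell\big(N_U(U)-N_U(H)\big)H'+\ell N_U(U)\partial_iV .
\]
Since $z$ and $\nabla U$ are bounded, its $\|\cdot\|_{-1}$ norm is at most $C(\|z\|+\|V\|/\delta)$. Next, $|\nabla y|^2-P^2=z\cdot(\nabla y-Pn)$. By \eqref{Ueq} and \eqref{yeq}, $y_t$ and $\Delta y-PP'$ differ from $\ell D\dv Z$ and $\dv z$ by terms of norm at most $C\|z\|+\cN$. Thus $\|f_1\|_{-1}\le C\|Z\|+\cN$, and, in view of \eqref{Vest},
\begin{equation}\label{cacc}
\cE\le C\|z\|+\cN .
\end{equation}

\smallskip
\emph{Step 3. The region where $y$ is small.} Let $k=y_t-\Delta y+PP'$. Subtracting \eqref{yeq} from the $\ell$-component of \eqref{Ueq} gives
\begin{align*}
k={}&\dv\big((\ell DH'-1)z+\ell D\nabla V\big)-(z\cdot n)(\ell DJ'-P')\\
&+\ell(N(U)-N(H))+\ell R+O(\ep)|y| .
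\end{align*}
By \eqref{close} and \eqref{Vest}, $k=\dv k_1+k_0$ with $\|k_0\|+\|k_1\|\le\cN$. From $z=\nabla y+Pn$ we compute
\begin{align*}
(\partial_t-\Delta+1)z={}&\big(1-(PP')'\big)z-P''\big(z\cdot(\nabla y-Pn)\big)n\\
&+\nabla k+P'kn+O(\ep)(|y|+|z|).
\end{align*}
The forward inverse of $\partial_t-\Delta+1$ maps $L^2H^{-2}$ to $L^2L^2$ with norm at most $1$, and $\dv$ maps $L^2$ to $H^{-2}$ with norm $1/2$. Since $\lambda/2+\lambda^2/4=3/4+o(1)$, \eqref{conj} implies that
\[
\|z\|\le C\|(\partial_t-\Delta+1)z\|_{-2}.
\]
Moreover, $1-(PP')'=6y(1-y)+o(1)$, and \eqref{class} gives $|y|+|\nabla y|\le C(y_+^{1/2}+\eta^{1/2})$. Hence
\[
\|z\|\le C\|y_+^{1/2}z\|+C\eta^{1/2}\|z\|+\cN .
\]
We now fix $\eta$ so that the middle term can be absorbed. Together with \eqref{cacc}, this gives, for small $\alpha_0$,
\begin{equation}\label{coerc}
\cE^2\le C\iint\omega\,y_+|z|^2+C'\cS^2 .
\end{equation}

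\smallskip
\emph{Step 4. The analogue of \eqref{model}.} Let $\varkappa=1+\lambda/P'(0)=2+o(1)$. The function $y(\lambda+P')-\varkappa P$ is $o(1)$ in $C^2(\cI)$. It vanishes to second order at $0$ and, by the choice of $\lambda$, it vanishes at $1$. Thus $(\lambda+P')/P-\varkappa/y$ is continuous and $o(1)$ on $\cI$, and
\[
E(y)=y_+^\varkappa\exp\int_0^y\Big(\frac{\lambda+P'(s)}{P(s)}-\frac\varkappa s\Big)ds
\]
satisfies $E=y_+^2+o(1)$ in $C^1(\cI)$. For a function $a$ of $y$, let $\cD a=\lambda a-Pa'$. Then
\begin{equation}\label{calD}
\nabla(\omega a)=\omega\,(\cD a\;n+a'z)\qquad\text{and}\qquad\cD(Ea)=-E(Pa)'.
\end{equation}
We define
\[
\Xi=E\Lambda,\qquad\Xi_1=\cD\Xi=-E(P\Lambda)',\qquad\psi=\int_0^y\Xi H'\,ds,\qquad\Theta=\Xi DJ .
\]
The rows $\Xi$ and $\Xi_1$ are bounded in $C^1(\cI)$ and vanish for $y\le0$. Moreover,
\begin{equation}\label{psi}
\psi\ge c\,y_+^{\varkappa+1},\qquad|\Xi|^2\le C\psi,\qquad\Xi'DH'=2y_++o(1),
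\end{equation}
and the last two identities in \eqref{ids} become
\begin{equation}\label{cancel}
(\cD\Xi_1)D+\Xi F^\delta_U(H)=0,\qquad\Xi_1DH'+\Xi DJ'=0 .
\end{equation}

We multiply \eqref{Ueq} by $\omega\Xi$ and integrate. Since $\Xi U_t=(\psi+\Xi V)_t-y_t\Xi'V$, the left side is
\[
\int\omega(\psi+\Xi V)\,dx\,\Big|_{t=\tau}-\iint\omega\big[\lambda\varrho_t(\psi+\Xi V)+y_t\Xi'V\big].
\]
On the right we integrate by parts twice, using \eqref{calD} and summing over $i$:
\begin{align*}
\int\omega\,\Xi D\dv Z&=-\int\omega\,(n_i\Xi_1+z_i\Xi')D(z_iH'+\partial_iV),\\
-\int\omega\,n_i\Xi_1D\partial_iV&=\int\omega\big[\cD\Xi_1+(z\cdot n)\Xi_1'+\Delta\varrho\,\Xi_1\big]DV .
\end{align*}
By \eqref{cancel}, the terms which are linear in $z$ or $V$ and carry no factor $\Delta\varrho$ cancel exactly. The right side is therefore
\begin{align*}
\iint\omega\Big[&-\Xi'DH'|z|^2-\Delta\varrho\,\Theta+\Xi R-z_i\Xi'D\partial_iV+\big((z\cdot n)\Xi_1'+\Delta\varrho\,\Xi_1\big)DV\\
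&+\Xi\big(N(U)-N(H)-N_U(H)V\big)\Big].
\end{align*}
The last term is $O(|V|^2/\delta)$, and $\psi+\Xi V\ge-C|V|^2$ by \eqref{psi}. Since $|\Xi|+|\Xi_1|\le C|y|$, all the terms which contain $V$ are controlled by \eqref{Vest}. We obtain
\begin{equation}\label{entropy}
\iint\omega\big(2y_+|z|^2+\Delta\varrho\,\Theta-\lambda\varrho_t\psi\big)\le o(1)\cE^2+C'\cS^2+C\|y\|\|R\| .
\end{equation}

\smallskip
\emph{Step 5. The curvature term.} For $y>0$ we have $(P/E)'=-\lambda/E$. Hence $\int_0^1\lambda\psi/E=\int_0^1\Lambda J$, and \eqref{sigma2} says that $\int_0^1(\Theta-\sigma\lambda\psi)/E=0$. It follows that
\[
b(y)=-\frac{E(y)}{P(y)}\int_0^y\frac{\Theta-\sigma\lambda\psi}E\,ds\quad(y>0),\qquad b(y)=0\quad(y\le0),
\]
is $C^1$ across $y=1$. The integrand is $O(s)$ near $0$, so $b\in C^1(\cI)$, $|b|\le C'y^2$ and $|b'|\le C'|y|$. By \eqref{calD},
\[
\omega(\Theta-\sigma\lambda\psi)=\omega\cD b=n\cdot\nabla(\omega b)-\omega b'\,z\cdot n .
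\]
Integrating by parts and using \eqref{rho}, we find
\[
\Big|\iint\omega\,\Delta\varrho\,(\Theta-\sigma\lambda\psi)\Big|\le C'\big(\ep^2\|y\|^2+\ep\|y\|\|z\|\big)\le\delta\cE^2+C'\cS^2 .
\]
We may thus replace $\Theta$ by $\sigma\lambda\psi$ in \eqref{entropy}. For small $\alpha_0$, \eqref{coerc} and the last inequality in \eqref{rho} give
\begin{equation}\label{almost}
\cE^2+\ep\iint\omega\psi\le C'\big(\cS^2+\|y\|\|R\|\big).
\end{equation}

\smallskip
\emph{Step 6. Conclusion.} We have
\[
0=\int\dv(\omega y^2n)=\int\omega\big(\lambda y^2-2yP+2y\,z\cdot n+y^2\Delta\varrho\big).
\]
Since $2yP-\lambda y^2\ge y^2/2$ for $y\le1/8$, and $\psi\ge c$ for $y\ge1/8$, it follows that $\|y\|^2\le C(\cE^2+\iint\omega\psi)$. Then \eqref{almost} yields
\[
\ep\|y\|^2\le C'\big(\ep^2\|y\|^2+\|R\|^2+\|y\|\|R\|\big),
\]
and so $\ep\|y\|\le C'\|R\|$ for small $\ep$. By \eqref{almost} and \eqref{Vest}, the same bound holds for $\ep\|V\|$. Since $|U|\le C|y|+|V|$, the proof is complete.
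\end{proof}

We deduce that the interface cannot enter a barrier.

\begin{proposition}\label{barrier}
For each small $\ep$, let $U$ be a solution of \eqref{resc} which satisfies \eqref{class} for all $t\ge0$, and set $U^\ep(x,t)=U(x/\ep,t/\ep^2)$. Assume that $|U^\ep(\cdot,0)|\le\eta_0$ in a neighborhood of $\overline\Omega_0$ independent of $\ep$. Then, for every $t'>0$, $U^\ep\to0$ uniformly in $\{\rho\ge0,\ t'\le t\le t_1\}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{tails}(i), there are $\kappa,\kappa'>0$ and a neighborhood $\mathcal O$ of $\overline\Omega_0$ such that, for small $\ep$,
\begin{equation}\label{early}
|U^\ep|+\ep|\nabla U^\ep|\le e^{-\kappa'/\ep}\quad\text{in }\ \mathcal O\times[\kappa\ep,3\kappa\ep].
\end{equation}
We fix $s<\min(s_0,\kappa')/3$, small compared with $\kappa$, such that $\{\rho(\cdot,0)\ge-3s\}\subset\mathcal O$. Let $\tau_\ep\in[3\kappa\ep,t_1]$ be the largest time such that $|U^\ep|\le\eta_0$ in $\{\rho\ge0,\ \kappa\ep\le t\le\tau_\ep\}$.

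In a time interval of length $\kappa\ep$ the barrier moves by $O(\ep)$. We may therefore apply Lemma~\ref{tails}(ii) with $l=\min(\rho,2s)/\ep-C'$. This gives
\begin{equation}\label{inner}
|U^\ep|+\ep|\nabla U^\ep|\le C'e^{-3\min(\rho,2s)/(4\ep)}\quad\text{in }\ \{\rho\ge s,\ 2\kappa\ep\le t\le\tau_\ep\}.
\end{equation}

Let $\zeta=\zeta_1(\ep\varrho)\zeta_2(\ep t)$, where the smooth functions $\zeta_j$ take values in $[0,1]$, $\zeta_1=1$ on $[-s,s]$ and is supported in $(-2s,2s)$, $\zeta_2=0$ on $[0,2\kappa]$ and $\zeta_2=1$ on $[3\kappa,\infty)$. Since $\nabla\zeta=O(\ep)$ and $\zeta^2(y+\eta)\le\zeta y+\eta$, Proposition~\ref{carl} applies to $\zeta U$ with $\tau=\tau_\ep/\ep^2$.

The residual $R$ of $\zeta U$ is bounded by $C'(|U|+|\nabla U|)$. In the variables of $U^\ep$, it is supported in the following three regions.
\begin{itemize}
\item Where $-2s\le\rho\le-s$, we have $\omega|R|^2\le C'e^{-\lambda s/\ep}$.
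\item Where $s\le\rho\le2s$, \eqref{inner} gives $\omega|R|^2\le C'e^{(\lambda-3/2)s/\ep}$.
\item Where $|\rho|\le2s$ and $2\kappa\ep\le t\le3\kappa\ep$, \eqref{early} gives $\omega|R|^2\le C'e^{2(\lambda s-\kappa')/\ep}$.
\end{itemize}
All three bounds are exponentially small, and the support of $\zeta$ has volume $O(\ep^{-d-2})$. Consequently $\iint\omega|\zeta U|^2\le e^{-c'/\ep}$.

By parabolic regularity, $\zeta U$ is Lipschitz in $(x,t)$ uniformly in $\ep$. It follows that $U^\ep$ is exponentially small in $\{0\le\rho\le s,\ 3\kappa\ep\le t\le\tau_\ep\}$. By \eqref{inner}, the same is true where $\rho\ge s$. For small $\ep$, continuity then forces $\tau_\ep=t_1$, and the claim follows.
\end{proof}

It remains to combine this with Lemma~\ref{geom}.

\begin{proof}[The proof of Theorem~\ref{main}]
We take $M$ from Lemma~\ref{apriori}, then $\eta$ from Proposition~\ref{carl}, and finally $B$ and $\alpha_0$ so small that all the preceding statements hold. The claim about $\sigma$ is contained in Lemma~\ref{profile}, and global existence and boundedness in Lemma~\ref{apriori}. With $\hat\ep=\ep/\delta$ and any $t_0\ge T_1\hat\ep^2$, the function
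\begin{equation}\label{shift}
U(x,t)=\delta^{-1}\big(u^\ep(\hat\ep x,\,t_0+\hat\ep^2t)-a_-\big)
\end{equation}
solves \eqref{resc} and satisfies \eqref{class} for all $t\ge0$.

Consider the points of $\R^d\times(0,\infty)$ which have no neighborhood where $u^\ep\to a_-$ uniformly. They form a relatively closed set, and we let $\Sigma$ be its closure in $\R^d\times[0,\infty)$. If a barrier starts at a time $t_0>0$ with $\overline\Omega_{t_0}\times\{t_0\}$ disjoint from $\Sigma$, then Proposition~\ref{barrier}, with $\hat\ep$ in place of $\ep$, applies to \eqref{shift}. Thus $\Sigma$ satisfies the assumption on barriers in Lemma~\ref{geom}.

Next we show that $\Sigma$ does not meet $\mathcal O_-\times\{0\}$. Let $\overline{B_{2s}(x_0)}\subset\mathcal O_-$, and let $\mathcal F_t$ be the flow of $\dot u=F(u)$. Since $a_-$ attracts compact subsets of its basin uniformly, there is $T\ge T_1/\delta^2$ such that
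\[
|\mathcal F_T(u_0(x))-a_-|\le\delta\eta_0/2\quad\text{for }\ x\in B_{2s}(x_0).
\]
For such $x$, the function $u^\ep(x+\ep\,\cdot,\ep^2\,\cdot)$ is a uniformly bounded solution of $u_t=D\Delta u+F(u)$. Its initial value tends to the constant $u_0(x)$ locally uniformly, and uniformly in $x$. By \eqref{gauss} and Gronwall's inequality in an exponentially weighted supremum norm, $u^\ep(x,\ep^2T)\to\mathcal F_T(u_0(x))$ uniformly in $B_{2s}(x_0)$.

We can now apply Proposition~\ref{barrier} to \eqref{shift} with $t_0=\ep^2T$ and the barrier $\{|x-x_0|^2<s^2-2\sigma d\,t\}$. We conclude that $u^\ep\to a_-$ locally uniformly in $B_{s/2}(x_0)\times(0,s^2/(4\sigma d))$. Hence $(x_0,0)\notin\Sigma$.

In view of \eqref{data}, $w\ge0$ on $\Sigma\cap\{t=0\}$, and Lemma~\ref{geom} gives $w\ge0$ on $\Sigma$. This means that $u^\ep\to a_-$ locally uniformly in $\{w<0,\ t>0\}$.

Exchanging $a_+$ and $a_-$ replaces $Q(x)$ and $\phi(x)$ by $Q(-x)$ and $\phi(-x)$, and leaves $\sigma$ unchanged. Since $-w$ also solves the equation in \eqref{ls}, the same argument shows that $u^\ep\to a_+$ locally uniformly in $\{w>0,\ t>0\}$.
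\end{proof}

\end{document}
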